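\documentclass{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}

\newcommand{\lm}{\longrightarrow}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\caln}{\mathcal{N}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Skl}{Skl}

\begin{document}

\begin{center}
  \LARGE \textbf{Centralisers in the quantum torus and the failure of L\"uroth's theorem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Suppose $q$ is not a root of unity. Makar-Limanov proved that centralisers in the quantum plane $k_q[x,y]$ are co-ordinate rings of rational curves. We settle the corresponding question for the quantum torus and its division ring of fractions $k_q(x,y)$, where the answer is the opposite. For every $g$, the quantum torus has a centraliser which is the co-ordinate ring of a smooth curve of genus $g$, and the function field of this curve is a maximal subfield of $k_q(x,y)$. Outside characteristic two, every elliptic curve arises from an explicit product of two Harper operators. The proof uses a Fourier-Mukai transform from a rational surface to the quantum torus. We also show that the Sklyanin division algebras have subfields of every genus.
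\end{abstract}

We work over an algebraically closed field $k$, whose characteristic is arbitrary unless we say otherwise.

\section{Introduction}

Since the work of Burchnall and Chaundy [BC], it has been known that commuting operators in one variable give rise to algebraic curves. The phenomenon is typical of non-commutative domains of Gelfand-Kirillov dimension two [BS]. If such a domain is viewed as the ring of functions on a non-commutative surface, then a centraliser in it amounts to a fibration of the surface over a commutative curve. For a commutative rational surface, L\"uroth's theorem says that the base of any fibration is rational. This paper asks if the same is true of non-commutative rational surfaces.

Artin's conjectural classification of non-commutative surfaces [A] contains three kinds of division algebra which play the role of $k(x,y)$. They are the Weyl skew field, the $q$-division ring $k_q(x,y)$ and the Sklyanin division algebras. For the first, the answer is known to be no. Dixmier [Dix] found commuting elements of the Weyl algebra which satisfy the equation of an elliptic curve, and Mironov [Mi14] found examples of every genus. There are also examples using difference operators with polynomial co-efficients [Mi07], which again lie in the Weyl skew field. These results give no information about $k_q(x,y)$, as it contains no copy of the Weyl algebra [AD].

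Recall that the quantum plane $k_q[x,y]$ is the algebra with defining relation $yx=qxy$. Inverting $x$ and $y$ gives the {\em quantum torus} $T = k_q[x^{\pm 1},y^{\pm 1}]$, and $D=k_q(x,y)$ is the division ring of fractions of either. Suppose that $q$ is not a root of unity. Artamonov and Cohn [AC] showed that the centraliser of a non-scalar element of $D$ is commutative, and a version of Burchnall-Chaundy theory for $q$-difference operators is given in [JSS]. As for which curves occur, the best result we know of is the following, and it points away from Dixmier's example.

\begin{thm} \label{tML}
[ML] The centraliser of a non-scalar element of $k_q[x,y]$ has field of fractions isomorphic to $k(t)$.
\end{thm}

This leaves open whether centralisers in $T$ and $D$ are rational too. To our knowledge, no example of positive genus was known in either ring. Our main result answers the question.

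\begin{thm} \label{tmain}
Suppose $q$ is not a root of unity and $g \geq 1$. There exist a smooth projective curve $X$ of genus $g$, a point $p \in X$ and an embedding of $R = \calo(X-p)$ in $T$ such that for every non-scalar $u \in R$
\begin{enumerate}
\item the centraliser of $u$ in $T$ is $R$.
\item the centraliser of $u$ in $D$ is $k(X)$.
\end{enumerate}
In particular, $k_q(x,y)$ has maximal subfields of every genus.
\end{thm}

The two theorems are reconciled by Newton polygons. We will see in proposition~\ref{prational} that an element of $T$ can only give an irrational curve if the origin is interior to its Newton polygon, which never happens in the quantum plane. In genus one, the examples are easy to write down.

\begin{thm} \label{telliptic}
Suppose that $q$ is not a root of unity and that $k$ does not have characteristic two. For $c \in k$ with $c^2 \neq 0,1$, the centraliser in $T$ of
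$$ \bigl(x + qx^{-1} - c(qy + y^{-1})\bigr)\bigl(qx + x^{-1} - c(y + qy^{-1})\bigr) $$
is isomorphic to $k[f,v]/\bigl(v^2 - qf(f-c)(cf-1)\bigr)$. Hence the function field of every elliptic curve is a maximal subfield of $k_q(x,y)$.
\end{thm}

The idea of the proof is as follows. To give a homomorphism $R \lm T$ is to give an $(R,T)$-bimodule which is free on one generator over $T$. Such a bimodule is a family of $T$-modules parametrised by $X-p$, and the underlying $T$-module is the Fourier-Mukai transform of the structure sheaf. Chan and Nyman [CN] use transforms of this type, defined by Cech cohomology, to construct maps from non-commutative surfaces to commutative curves. The difficulty for us is that the transform usually has large rank. We control it by starting with a family parametrised by a rational surface $S$, whose members vanish along an anticanonical curve $E$. The transform then cannot distinguish between line bundles which differ by a multiple of $E$. If $C$ is a suitable exceptional curve, it follows that every integral curve $X$ in the linear system $|C+gE|$ gives the same $T$-module as $C$ does, namely $T$ itself. On the other hand, the general such $X$ has genus $g$.

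The geometric ingredients are not new. The surface $S$ is one of Sakai's $q$-Painlev\'e surfaces [Sa]. Rains [R16, R19] has shown that such surfaces are moduli spaces of sheaves on non-commutative surfaces and has constructed derived equivalences between them. Our transform should be seen as an explicit relative of his, though we will not use his results. The curves in $|C+gE|$ are the Du Val curves studied in [ABFS].

Part~I collects the commutative geometry we need, and part~II proves theorems~\ref{tmain} and \ref{telliptic}. In part~III, we use Du Val curves on a different surface to treat the Sklyanin division algebras $\Skl(J,\tau)$, whose definition is recalled there.

\begin{thm} \label{tskl}
Suppose $k$ does not have characteristic two, and let $\tau$ be a point of infinite order on an elliptic curve $J$. Then $\Skl(J,\tau)$ contains function fields of curves of every genus.
\end{thm}

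Together with Mironov's theorem, this shows that L\"uroth's theorem fails in every genus for each complex division algebra on Artin's list which is not finite over its centre (corollary~\ref{cartin}). We do not determine which curves of a given genus $g \geq 2$ occur.

\textbf{Notation:} The letters $T,D$ always denote the quantum torus with parameter $q \in k^*$ and its division ring of fractions. All $T$-modules are right modules, so matrices over $T$ act on column vectors from the left. Tensor products of the form $T \otimes -$ are over $k$.

\part{Curves on Halphen pairs}

This part is purely commutative. In section~\ref{sduval}, we produce curves of every genus which meet an anticanonical divisor just once. In section~\ref{ssurface}, we introduce the surface which will parametrise our family of $T$-modules.

\section{Du Val curves} \label{sduval}

In this section, we recall the construction of Du Val curves. The case where $E$ is smooth and $k = \mathbb{C}$ can be found in [ABFS], as can the degeneration used below. We need singular $E$ and arbitrary characteristic, so we include a proof.

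\begin{defn} \label{dhalphen}
A {\em Halphen pair} $(S,E)$ consists of a smooth projective rational surface $S$ and an anticanonical divisor $E$ such that
\begin{enumerate}
\item $E$ is a smooth elliptic curve or a nodal cycle of smooth rational curves.
\item $\calo_E(E)$ is non-trivial, and has degree zero on every component of $E$.
\end{enumerate}
The {\em order} of the pair is the order of $\calo_E(E)$ in the Picard group of $E$.
\end{defn}

We will use two standard facts about such a curve $E$. A non-trivial line bundle which has degree zero on every component has no cohomology. A line bundle which has degree one on one component and degree zero on the others is isomorphic to $\calo_E(p)$ for a unique smooth point $p$, and has $h^0 = 1, h^1 = 0$.

Note that a $(-1)$-curve $C \subset S$ satisfies $C.E = 1$, so is not a component of $E$.

\begin{prop} \label{pduval}
Let $(S,E)$ be a Halphen pair and $C \subset S$ a $(-1)$-curve. For every $g \geq 0$, the linear system $|C + gE|$ contains a smooth irreducible curve $X_g$ of genus $g$. It meets $E$ transversally in a single point.
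\end{prop}
\textbf{Proof.} Let $\call_g = \calo_S(C+gE)$ and write $\call_g|_E \simeq \calo_E(p_g)$. Since $\calo_E(E)$ is non-trivial, we have $p_g \neq p_{g-1}$. Now $H^1(\calo_S) = H^1(\calo_C(C)) = 0$ so $H^1(\call_0) = 0$. The exact sequences
$$ 0 \lm \call_{g-1} \lm \call_g \lm \calo_E(p_g) \lm 0 $$
then show that $H^1(\call_g) = 0$ for all $g \geq 0$. They also show that for $g \geq 1$, there is a section $s \in H^0(\call_g)$ whose only zero on $E$ is $p_g$.

We start with $X_0 = C$ and suppose that $X_{g-1}$ has been found. It meets $E$ at $p_{g-1}$. Hence $X_{g-1} + E$ is a nodal curve, say with equation $s_0 \in H^0(\call_g)$, and $s$ vanishes at none of its nodes. Consider the family $s_0 + ts = 0$ over the affine $t$-line. Near a node of the fibre $t=0$, the total space is the graph of the function $-s_0/s$, which in suitable formal co-ordinates is $\xi\eta$. The node is therefore an isolated point of the locus where the family is not smooth. This locus is proper over the $t$-line, so it cannot dominate the line. Thus a general member $X_g$ of the family is smooth.

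Serre duality gives $H^1(\calo_S(-X_g)) \simeq H^1(\call_{g-1})^* = 0$ so $X_g$ is connected. Finally $X_g^2 = 2g-1$ and $X_g.E = 1$. The genus is thus $g$ by adjunction, and $X_g$ meets $E$ as asserted.
\vspace{2mm}

The next result is not needed for the main theorems. It shows that, unlike the curves in [Mi14], ours are far from being hyperelliptic when $g$ is large.

\begin{prop} \label{pgonality}
Suppose that $k = \mathbb{C}$ and $(S,E)$ has infinite order. Then any non-constant map $X_g \lm \PP^1$ has degree $d$ satisfying $(d+1)^2 \geq 2g-1$.
\end{prop}
\textbf{Proof.} Serrano [Se, theorem~3.1] shows that a degree $d$ map to $\PP^1$, from a smooth irreducible curve $X$ on a smooth projective surface, extends to a morphism on the surface if $X^2 > (d+1)^2$. If the proposition fails, we thus obtain a morphism $S \lm \PP^1$ whose fibre $F$ satisfies $F.X_g = d$. If $F.E = 0$, then Zariski's lemma shows that some multiple $nE$ is a connected component of a fibre. This makes $\calo_E(nE)$ trivial, which is not allowed. Hence $d = F.C + gF.E \geq g$, contradicting $(d+1)^2 < 2g-1$.

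\section{A blowup of $\PP^1 \times \PP^1$} \label{ssurface}

In this section, we construct the Halphen pair used in part~II. It depends on $q$ and on a scalar $c \in k^*$, which we now fix.

Let $a,b$ be affine co-ordinates on $\PP^1 \times \PP^1$. We refer to the open set where $a,b \in k^*$ as {\em the torus}. Let $\Sigma$ be the blowup at $(\infty,\infty),(\infty,0),(0,0),(0,\infty)$, and let $A_1,A_2,A_3,A_4$ be the respective exceptional curves. Let $N_1,N_2,N_3,N_4$ be the strict transforms of the lines $a = \infty,\ b = 0,\ a=0,\ b = \infty$. The complement of the torus in $\Sigma$ is the anticanonical cycle
$$ A_1 + N_1 + A_2 + N_2 + A_3 + N_3 + A_4 + N_4, $$
written in cyclic order, and $A_i^2 = -1, N_i^2 = -2$. Reading indices modulo four, the divisors $A_i + N_i + A_{i+1}$ for $i = 1,2,3,4$ are the polar divisors of $a,b^{-1},a^{-1},b$ respectively.

Let $A_i^{\circ}$ denote $A_i$ with the two nodes of the cycle removed. It is identified with $k^*$ by the co-ordinate $t_i$, where
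$$ t_1 = b/a, \quad t_2 = 1/ab, \quad t_3 = a/b, \quad t_4 = ab. $$
We put $(c_1,c_2,c_3,c_4) = (c,c,qc,c)$ and let $z_i \in A_i^{\circ}$ be the point where $c_it_i = 1$. Finally, let $\pi: S \lm \Sigma$ be the blowup at $z_1,\ldots,z_4$, let $C_1,\ldots,C_4$ be its exceptional curves and let $E$ be the strict transform of the cycle above.

\begin{prop} \label{ppair}
If $q \neq 1$ then $(S,E)$ is a Halphen pair. It has infinite order if $q$ is not a root of unity.
\end{prop}
\textbf{Proof.} The divisor $E$ is an anticanonical cycle of $(-2)$-curves, so $\calo_E(E)$ has degree zero on each component. It suffices to show that if this bundle has finite order $n \geq 1$, then $q^n = 1$.

For $0<j<n$ the bundle $\calo_E(jE)$ has no cohomology, so $H^1(\calo_S((n-1)E)) = 0$. A nowhere vanishing section of $\calo_E(nE)$ thus lifts to $S$. The lift is a Laurent polynomial in $a,b$ whose exponents $(i,j)$ satisfy $|i| + |j| \leq n$. Its leading part along $A_i$ is a polynomial in $t_i$ of degree at most $n$. This is non-zero and vanishes to order $n$ at $z_i$, so it is a scalar multiple of $(1 - c_it_i)^n$. Hence the co-efficients $\alpha,\beta,\gamma,\delta$ of $a^n,b^n,a^{-n},b^{-n}$ are non-zero and satisfy
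$$ \beta = (-c)^n\alpha, \quad \delta = (-c)^n \alpha, \quad \delta = (-qc)^n\gamma, \quad \beta = (-c)^n \gamma. $$
These equations force $q^n = 1$.

\part{Centralisers in the quantum torus}

We keep the notation of section~\ref{ssurface} for the whole of this part. In section~\ref{sfamily}, we construct a family of $T$-modules on $S$, and in section~\ref{sfm} we compute its Fourier-Mukai transform. This gives the embedding in theorem~\ref{tmain}. To see that the image is a full centraliser, we need some facts about Newton polygons, which are the subject of section~\ref{snewton}. The proofs are completed in sections~\ref{sproof} and \ref{sgenusone}.

\section{A family of $T$-modules} \label{sfamily}

In this section, we study the matrix
$$ \Lambda = \begin{pmatrix} x - a & y - b \\ c(1 - b^{-1}y^{-1}) & 1 - a^{-1}x^{-1} \end{pmatrix}, $$
whose entries lie in $T \otimes k[a^{\pm 1},b^{\pm 1}]$. When $q=1$, its determinant is $H(x,y) - H(a,b)$ where $H = x + x^{-1} - c(y+y^{-1})$ is the symbol of the Harper operator. For a point $z$ of the torus, we let $M_z$ be the cokernel of $\Lambda(z): T^2 \lm T^2$.

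If $(\lambda_{ij})$ is a $2 \times 2$ matrix over a ring and $\lambda_{11}$ is a unit, then its {\em Schur complement} is $\lambda_{22} - \lambda_{21}\lambda_{11}^{-1}\lambda_{12}$. The matrix has the same cokernel as its Schur complement, and is invertible precisely when the latter is a unit.

Let $T_x$ be the Ore localisation of $T$ at the non-zero polynomials in $x$. It is a skew Laurent ring in $y$ over $k(x)$. By the {\em $x$-rank} of a $T$-module $N$, we mean the dimension of $N \otimes_T T_x$ over $k(x)$. For $u \neq 0$, the dimension of $T_x/uT_x$ is the difference between the highest and lowest exponents of $y$ in $u$.

\begin{lemma} \label{lrank}
For every point $z$ of the torus, $M_z$ has $x$-rank two. In particular, it is non-zero.
\end{lemma}
\textbf{Proof.} Over $T_x$, the entry $x-a$ is a unit and the Schur complement is
$$ 1 - a^{-1}x^{-1} - c(1 - b^{-1}y^{-1})(x-a)^{-1}(y-b). $$
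Its extreme terms in $y$ are $-c(x-a)^{-1}y$ and $-cy^{-1}(x-a)^{-1}$.
\vspace{2mm}

We wish to extend $\Lambda$ across the boundary. Put $B_i = A_i + N_i$. From the polar divisors listed in section~\ref{ssurface}, we see that $\Lambda$ defines a morphism
$$ \Lambda: T \otimes \bigl(\calo(-B_2) \oplus \calo(-B_4)\bigr) \lm T \otimes \bigl(\calo(B_1) \oplus \calo(B_3)\bigr) $$
of right $T \otimes \calo_{\Sigma}$-modules. We denote the pull-backs to $S$ of its source and target by $\calf_0$ and $\calg$.

\begin{prop} \label{pextend}
There is a locally free $T \otimes \calo_S$-module $\calf$ containing $\calf_0$ such that
\begin{enumerate}
\item $\calf/\calf_0 \simeq \bigoplus_{i=1}^4 T \otimes \calo_{C_i}(-1)$.
\item $\Lambda$ extends to a morphism $\calf \lm \calg$ whose restriction to each component of $E$ is an isomorphism.
\end{enumerate}
\end{prop}
\textbf{Proof.} We first look along the curves $N_i$. Let $n_i$ be a section defining $N_i$ and $\alpha_i$ a section defining $A_i + N_i + A_{i+1}$, chosen so that $a = \alpha_3/\alpha_1$ and $b = \alpha_2/\alpha_4$. As a matrix of sections of line bundles on $\Sigma$, we have
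$$ \Lambda = \begin{pmatrix} n_2(\alpha_1 x - \alpha_3) & n_1(\alpha_4 y - \alpha_2) \\ cn_3(\alpha_2 - \alpha_4y^{-1}) & n_4(\alpha_3 - \alpha_1x^{-1}) \end{pmatrix}. $$
On $N_i$ we have $n_i = \alpha_i = 0$, whilst $n_{i-1},n_{i+1}$ and $\alpha_{i+2}$ vanish nowhere. Thus one entry of $\Lambda|_{N_i}$ is zero, and each of the two entries sharing a row or column with it is a nowhere vanishing section times a unit of $T$. It follows that $\Lambda|_{N_i}$ is invertible.

We now look along the $A_i$. At the two nodes on $A_i$, the matrix is invertible by the previous paragraph. It remains invertible on a neighbourhood of these points in $A_i$, as we will see from its Schur complement. To compute this, we trivialise the line bundles near $A_i^{\circ}$ using the local equation $a^{-1}$ for $A_1,A_2$ and $a$ for $A_3,A_4$. The restrictions of $\Lambda$ to $A_1^{\circ},\ldots,A_4^{\circ}$ are then
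$$ \begin{pmatrix} -1 & -t_1 \\ c & 1 \end{pmatrix}, \quad
\begin{pmatrix} -1 & y \\ -ct_2y^{-1} & 1 \end{pmatrix}, \quad
\begin{pmatrix} x & y \\ -ct_3y^{-1} & -x^{-1} \end{pmatrix}, \quad
\begin{pmatrix} x & -t_4 \\ c & -x^{-1} \end{pmatrix}. $$
Since $y^{-1}x^{-1}y = qx^{-1}$, their Schur complements are
$$ 1 - c_1t_1, \quad 1 - c_2t_2, \quad -x^{-1}(1 - c_3t_3), \quad -x^{-1}(1 - c_4t_4). $$
In each case, multiplying rows on the left and columns on the right by monomials of $T$ turns $\Lambda|_{A_i}$ into a matrix of scalar sections on the whole of $A_i$. Invertibility of such a matrix is an open condition which can be checked point by point. Hence $\Lambda|_{A_i}$ is invertible away from $z_i$.

At $z_i$, the top left entry is a unit and the Schur complement vanishes. Therefore $\Lambda(z_i)$ kills a vector $v_i \in T^2$ whose second entry is 1. Let $e_1$ be the first standard basis vector. Over a neighbourhood of $z_i$, the vectors $e_1,v_i$ form a basis for $\calf_0$ and we define
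$$ \calf = e_1 (T \otimes \calo_S) \oplus v_i (T \otimes \calo_S(C_i)). $$
Away from the $C_i$, we let $\calf = \calf_0$. Part i) is clear. Since $\Lambda v_i$ vanishes at $z_i$, its pull-back vanishes along $C_i$, so $\Lambda$ extends to $\calf$.

It remains to check invertibility on the strict transform of $A_i$ near the point over $z_i$. Passing to the basis $e_1,v_i$ does not alter the Schur complement. Passing from $\calf_0$ to $\calf$ then divides it by a local equation for $C_i$. This equation restricts to a uniformiser of $A_i$ at $z_i$, as does $1 - c_it_i$. The new Schur complement is thus a unit and part ii) is proved.

\section{The Fourier-Mukai transform} \label{sfm}

In this section, we let $\calk$ be the complex $\calf \lm \calg$ of proposition~\ref{pextend}, placed in degrees $-1,0$. Fix a finite affine open cover of $S$. Given a quasi-coherent sheaf $\caln$ on $S$, we define $\Phi(\caln)$ to be the total Cech complex of $\calk \otimes_S \caln$. It is a complex of $T$-modules which computes hypercohomology. The functor $\Phi$ commutes with direct limits, and it is exact since $\calf$ and $\calg$ are flat over $\calo_S$.

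\begin{lemma} \label{lboundary}
If $\caln$ is a coherent sheaf whose support lies in $E$, then $\Phi(\caln)$ is acyclic. Consequently, if $\call$ is a line bundle and $Z$ is a divisor supported on $E$, then $\Phi(\call)$ and $\Phi(\call(Z))$ have isomorphic cohomology.
\end{lemma}
\textbf{Proof.} The sheaf $\caln$ has a finite filtration, each of whose factors is a module over the structure sheaf of a component of $E$. Tensoring $\calk$ with such a factor gives an acyclic complex by proposition~\ref{pextend}ii). For the last statement, note that $\call$ and $\call(Z)$ both contain $\call(-nE)$ for $n \gg 0$, with quotients supported on $E$.
\vspace{2mm}

The key computation is the following.

\begin{prop} \label{pcompute}
\begin{enumerate}
\item The complex $\Phi(\pi^*\calo(-B_1-B_3))$ is acyclic.
\item The complex $\Phi(\pi^*\calo(-B_3))$ has cohomology only in degree zero. This cohomology is the free $T$-module on the section $m = (0,1)$ of
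$$\calg \otimes_S \pi^*\calo(-B_3) = T \otimes \pi^*\bigl(\calo(B_1 - B_3) \oplus \calo\bigr).$$
\end{enumerate}
\end{prop}
\textbf{Proof.} If $\call$ is a line bundle on $\Sigma$, then $\pi^*\call$ is trivial on each $C_i$. By proposition~\ref{pextend}i), the sheaf $(\calf/\calf_0) \otimes_S \pi^*\call$ has no cohomology. We may thus replace $\calf$ with $\calf_0$ and compute on $\Sigma$.

If $Z \subset \Sigma$ is a connected chain of smooth rational curves, then $H^*(\calo_{\Sigma}) \lm H^*(\calo_Z)$ is an isomorphism, so $\calo(-Z)$ has no cohomology. The four line bundles which occur in part i) are
$$ \calo(-B_1-B_2-B_3), \quad \calo(-B_3-B_4-B_1), \quad \calo(-B_3), \quad \calo(-B_1). $$
All of them have this form, which proves i). The four which occur in part ii) are
$$ \calo(-B_2-B_3), \quad \calo(-B_3-B_4), \quad \calo(B_1-B_3), \quad \calo. $$
The first two have no cohomology for the same reason. For the third, note that $B_1$ and $B_3$ are disjoint, so there is an exact sequence
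$$ 0 \lm \calo(-B_3) \lm \calo(B_1 - B_3) \lm \calo_{B_1}(B_1) \lm 0. $$
The right hand term has degree $0$ on $A_1$ and degree $-1$ on $N_1$, so it has no cohomology either. Only $H^0(T \otimes \calo) = T$ remains, and this proves ii).
\vspace{2mm}

We can now construct the embedding. Below, $\call$ denotes $\pi^*\calo(-B_3)$.

\begin{thm} \label{tembed}
Let $g \geq 1$ and let $X \in |C_1 + gE|$ be an integral curve. Let $p$ be the point where $X$ meets $E$ and $R = \calo(X-p)$. Then the $(R,T)$-bimodule
$$ M = \coker\Bigl( H^0\bigl(X-p, (\calf \otimes_S \call)|_X\bigr) \lm H^0\bigl(X-p,(\calg \otimes_S \call)|_X\bigr) \Bigr) $$
is free over $T$ on the image of $m$. The equation $fm = m\phi(f)$ defines an injective $k$-algebra homomorphism $\phi: R \lm T$.
\end{thm}
\textbf{Proof.} The divisor $\pi^*B_1 - C_1$ is supported on $E$. Hence $\call(-X)$ is isomorphic to $\pi^*\calo(-B_1-B_3)$ twisted by a divisor supported on $E$. Lemma~\ref{lboundary} and proposition~\ref{pcompute}i) show that $\Phi(\call(-X))$ is acyclic, so
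$$ \Phi(\call) \lm \Phi(\call|_X) $$
is a quasi-isomorphism. Let $j: X-p \lm S$ be the inclusion. Then $j_*j^*\call$ is the direct limit of the sheaves $\call(nE)|_X$, so lemma~\ref{lboundary} shows that
$$ \Phi(\call|_X) \lm \Phi(j_*j^*\call) $$
is a quasi-isomorphism too. As $X-p$ is affine, the degree zero cohomology of the last complex is $M$. Proposition~\ref{pcompute}ii) now shows that $M$ is free on $m$.

The actions of $R$ and $T$ commute, so $\phi$ is a homomorphism. Now $X^2 > 0$, so $X$ is neither one of the $C_i$ nor a component of $E$. It therefore has infinitely many points $z$ in the torus. At any such point, $k(z) \otimes_R M = M_z$ is non-zero by lemma~\ref{lrank}. An element of $\ker \phi$ annihilates $M$, so it vanishes at all these points and must be zero.
\vspace{2mm}

\textbf{Remark:} The only condition on $q$ needed so far is $q \neq 1$. It is used in propositions~\ref{ppair} and \ref{pduval} to ensure that integral curves $X$ exist.

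\section{Newton polygons} \label{snewton}

For the rest of this part, we assume that $q$ is not a root of unity. In this section, we record some general facts about centralisers. The leading term arguments are of a kind familiar from the theory of commuting differential operators.

The {\em Newton polygon} of a non-zero $u \in T$ is the convex hull of the exponents $(i,j)$ of the monomials $x^iy^j$ which occur in $u$. For $\theta \in \mathbb{R}^2$, let $h_u(\theta)$ be the maximum value of the linear form $\theta$ on this polygon. Then $u \mapsto -h_u(\theta)$ is a valuation on $T$, so it extends to $D$ on putting $h_{uv^{-1}} = h_u - h_v$. For every $w \in D^*$, the function $h_w$ is continuous and piecewise linear. If $\theta$ has irrational slope, then $w$ has a {\em leading term} $\lambda x^iy^j$ at $\theta$, where $\lambda \in k^*$. It depends multiplicatively on $w$, and its exponent is the gradient of $h_w$ at $\theta$.

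\begin{prop} \label{prational}
Let $u \in T$ be a non-scalar element whose Newton polygon does not contain the origin in its interior. Then any subfield $K \subset D$ which is an algebraic extension of $k(u)$ is isomorphic to $k(t)$.
\end{prop}
\textbf{Proof.} The non-zero exponents of $u$ generate a convex cone which is not all of $\mathbb{R}^2$. They thus lie in a closed half-plane whose boundary passes through the origin and through one of them. After a monomial change of variables, we may assume that $u$ is a polynomial in $y^{-1}$ whose constant co-efficient $u_0 \in k[x^{\pm 1}]$ is not a scalar.

The valuation $w \mapsto -h_w(0,1)$ on $D$ has residue field $k(x)$, and the residue of $u$ is $u_0$. This is transcendental over $k$, so the valuation is trivial on $k(u)$ and hence on $K$. Thus $K$ embeds in $k(x)$ and the classical L\"uroth theorem applies.
\vspace{2mm}

In the remaining case, the centraliser carries a degree function.

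\begin{lemma} \label{ldegree}
Suppose the Newton polygon of $u \in T$ contains the origin in its interior, and let $K$ be the centraliser of $u$ in $D$. For $w \in K^*$, put $\deg w = h_w(0,1) \in \Z$.
\begin{enumerate}
\item For every $w \in K^*$, the function $h_w$ is a constant multiple of $h_u$.
\item If $\deg w = \deg w'$, then for some $\lambda \in k$ the element $w - \lambda w'$ is zero or has smaller degree.
\item Non-zero elements of $K \cap T$ have non-negative degree.
\end{enumerate}
\end{lemma}
\textbf{Proof.} Our assumption means that $h_u > 0$ on $\mathbb{R}^2 - 0$. At any $\theta$ of irrational slope, the leading terms of $u$ and $w$ commute. Since $q$ is not a root of unity, their exponents are linearly dependent. Hence $h_w/h_u$ is constant on each of finitely many cones which cover $\mathbb{R}^2 - 0$. By continuity it is constant, which proves i).

If $\deg w = \deg w'$ then i) gives $h_w = h_{w'}$. Fix $\theta$ of irrational slope and choose $\lambda$ so that $w$ and $\lambda w'$ have the same leading term there. Unless $w = \lambda w'$, we have $h_{w - \lambda w'}(\theta) < h_w(\theta)$, so ii) follows from i). Finally, any non-zero $w \in T$ satisfies $h_w(\theta) + h_w(-\theta) \geq 0$, so iii) also follows from i).
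\vspace{2mm}

The next lemma lets us pass from centralisers in $T$ to centralisers in $D$.

\begin{lemma} \label{lclear}
If $w \in D$ commutes with $u \in T$, then $P(u)w \in T$ for some non-zero polynomial $P$.
\end{lemma}
\textbf{Proof.} Left multiplication by $u$ is an endomorphism of $N = (T + wT)/T$. This module is a proper quotient of $T$, so it has finite $x$-rank. In other words, $N \otimes_T T_x$ is a finite dimensional $q$-difference module over $k(x)$. The fixed field of $x \mapsto qx$ is $k$, so the endomorphism ring of this difference module is finite dimensional over $k$. Hence there is a non-zero polynomial $P_1$ such that $P_1(u)N$ is $k[x]$-torsion. By symmetry, there is a non-zero $P_2$ such that $P_2(u)N$ is $k[y]$-torsion.

Let $P = P_1P_2$. Then $P(u)N$ is a submodule which is torsion over both $k[x]$ and $k[y]$. If it is non-zero, it contains an eigenvector $n$ for $x$. The elements $ny^j$ are then eigenvectors for $x$ with distinct eigenvalues, so they are linearly independent. This contradicts $k[y]$-torsion. Thus $P(u)N = 0$ as required.

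\section{Centralisers of arbitrary genus} \label{sproof}

In this section, we combine the previous results.

\vspace{2mm}\noindent
\textbf{Proof of theorem~\ref{tmain}.} By propositions~\ref{ppair} and \ref{pduval}, there is a smooth irreducible curve $X \in |C_1 + gE|$ of genus $g$. We use theorem~\ref{tembed} to identify $R = \calo(X-p)$ with a subalgebra of $T$, and $k(X)$ with a subfield of $D$. Fix a non-scalar $u \in R$ and let $K \supseteq k(X)$ be its centraliser in $D$. As $g \geq 1$, proposition~\ref{prational} shows that the origin is interior to the Newton polygon of $u$. We may therefore use lemma~\ref{ldegree}.

We claim that for $f \in k(X)^*$, the integer $\deg f$ is the order $n(f)$ of the pole of $f$ at $p$. The two functions $f \mapsto -h_f(0,\pm 1)$ are integer valued valuations on $k(X)$. They are negative on $u$, whose only pole is $p$. Hence there are positive integers $\kappa_+,\kappa_-$ such that
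$$ h_f(0,\pm 1) = \kappa_{\pm}\, n(f). $$
Choose a non-scalar $f \in R$ with $n(f)$ not divisible by the characteristic. After subtracting a general scalar, we may assume that $f$ has $n(f)$ distinct zeros, all of which lie in the torus. Then
$$ T/fT \simeq M/fM \simeq \bigoplus_{f(z) = 0} M_z. $$
The left hand side has $x$-rank $(\kappa_+ + \kappa_-)n(f)$, and the right hand side has $x$-rank $2n(f)$ by lemma~\ref{lrank}. Thus $\kappa_+ = \kappa_- = 1$, which proves the claim.

Let $Z = K \cap T$ be the centraliser of $u$ in $T$. By the claim and Riemann-Roch, $R$ has elements of every sufficiently large degree. Lemma~\ref{ldegree}ii),iii) now shows that $Z/R$ is finite dimensional. It is thus annihilated by some non-zero element of $R$, so $Z \subset k(X)$. Moreover $Z$ is a ring which is finite over $R$. Since $R$ is integrally closed, we conclude that $Z = R$. This proves i).

If $w \in K$, then lemma~\ref{lclear} gives a non-zero polynomial $P$ with $P(u)w \in Z = R$. Hence $w \in k(X)$, which proves ii). A subfield which is the centraliser of one of its own elements is maximal, so the last assertion follows too. In genus zero, one can take the centraliser $k(x)$ of $x$.

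\section{Genus one} \label{sgenusone}

In this section, we compute the embedding of theorem~\ref{tembed} when $g=1$. We assume that $k$ does not have characteristic two and that $c^2 \neq 1$.

\vspace{2mm}\noindent
\textbf{Proof of theorem~\ref{telliptic}.} Consider the Laurent polynomial
$$ F(a,b) = qa + a^{-1} - c(b + qb^{-1}). $$
It defines an anticanonical curve on $\Sigma$ which is disjoint from the $N_i$ and meets each $A_i$ transversally in one point. These points are $z_2,z_3,z_4$ and the point $p \neq z_1$ of $A_1$ where $ct_1 = q$. The strict transform $X$ of the curve thus lies in $|C_1 + E|$.

Let $f = ab$. In the co-ordinates $a,f$ on the torus, $X$ has equation $qa^2(f-c) = f(cf-1)$. It is therefore integral. Putting $v = qa(f-c)$, we see that it is birational to the smooth cubic
$$ v^2 = qf(f-c)(cf-1). $$
As $X$ has arithmetic genus one, it is isomorphic to this cubic. The only pole of $f$ on $X$ is $p$, so $R = \calo(X-p)$ is the algebra in the statement of the theorem.

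We now find $\phi(f)$. Since $M$ is torsion-free over $R$, we may compute after restricting to the part of $X$ in the torus. There $M$ has generators $e = (1,0), m = (0,1)$ and the columns of $\Lambda$ give the relations
$$ e(x-a) = -cm(1 - b^{-1}y^{-1}), \qquad e(y-b) = -m(1 - a^{-1}x^{-1}). $$
Let
$$ u_1 = x + qx^{-1} - c(qy + y^{-1}), \qquad u_2 = qx + x^{-1} - c(y + qy^{-1}). $$
Multiply the two relations on the right by $qy - b$ and $qa - x$ respectively and add. Using $yx = qxy$, we obtain
$$ (1-q)ab\, e = m\bigl(u_1 - F(a,b)\bigr). $$
If instead we multiply by $q - a^{-1}x^{-1}$ and $-c(1 - qb^{-1}y^{-1})$, we obtain
$$ e\bigl(u_2 - F(a,b)\bigr) = c(1-q)\,m. $$
Now $F$ vanishes on $X$, so $mu_1u_2 = c(1-q)^2 fm$. Hence $u_1u_2 = c(1-q)^2\phi(f)$. The argument of section~\ref{sproof} applies to any smooth irreducible member of $|C_1+E|$, so the centralisers of $u_1u_2$ in $T$ and $D$ are $R$ and $k(X)$.

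Finally, the cubic has branch points $0,c,c^{-1},\infty$, so it is the Legendre curve with parameter $c^2$. Every elliptic curve therefore occurs, and the theorem is proved.

\part{Sklyanin division algebras}

In this part, $k$ does not have characteristic two and $\tau$ is a point of infinite order on an elliptic curve $J$. Let $F = k(J)$, and let $\sigma,\iota$ be the automorphisms of $F$ given by pull-back along $z \mapsto z + \tau$ and $z \mapsto -z$. The skew Laurent ring $F[t^{\pm 1};\sigma]$, in which $tf = \sigma(f)t$, has a division ring of fractions $F(t;\sigma)$. Since $\iota\sigma\iota = \sigma^{-1}$, we can extend $\iota$ to an automorphism of $F(t;\sigma)$ of order two by setting $\iota(t) = t^{-1}$. We take the fixed ring
$$ \Skl(J,\tau) = F(t;\sigma)^{\iota} $$
as our definition of the {\em Sklyanin division algebra}. For its interpretation as the function field of a non-commutative plane or quadric, see [A], [VdB] and [R16].

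Mumford [Mu] and Krichever [Kr] construct commuting difference operators from a curve with two marked points. The case where the co-efficients are elliptic functions is studied in [KZ]. We need a version of this which respects $\iota$. To find the curves, we pass to the quotient of a ruled surface by an involution, as Treibich and Verdier [TV] do for differential operators.

\section{Symmetric covers of an elliptic curve} \label{scovers}

In this section, we produce the spectral data from a second Halphen pair.

\begin{prop} \label{pcovers}
For every $g \geq 1$, there is a smooth irreducible projective curve $\tilde{X}$ with an involution $\iota$, a non-constant map $\psi: \tilde{X} \lm J$ and distinct points $p_+,p_-$ such that
\begin{enumerate}
\item $\psi\iota = -\psi$ and $\iota(p_+) = p_-$.
\item $\psi^*\bigl((\tau) - (0)\bigr)$ is linearly equivalent to $p_+ - p_-$.
\item $X = \tilde{X}/\iota$ has genus $g$.
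\end{enumerate}
\end{prop}
\textbf{Proof.} Let $L = \calo_J((\tau) - (0))$ and let $\rho: P = \PP(\calo \oplus L) \lm J$ be the associated ruled surface. It has disjoint sections $J_+,J_-$ with $\calo_P(J_+ - J_-) \simeq \rho^*L$. An isomorphism $[-1]^*L \simeq L^{-1}$ lifts $[-1]$ to an automorphism $\iota$ of $P$ which swaps the two sections. In local fibre co-ordinates, it has the form $(z,w) \mapsto (-z,\varepsilon(z)/w)$. Its square multiplies $w$ by a constant and is the identity on the fibre over 0, so $\iota$ is an involution. It has eight isolated fixed points, none of which lie on $J_{\pm}$.

Let $S'$ be the minimal resolution of the eight ordinary double points of $P/\iota$, and let $E' \simeq J$ be the common image of $J_+$ and $J_-$. The form $dz \wedge dw/w$ is $\iota$-invariant and has divisor $-J_+ - J_-$, so $E'$ is anticanonical. Also $\iota$ acts on $H^1(\calo_P) = H^1(\calo_J)$ by $-1$, so $H^1(\calo_{S'}) = 0$. Thus $S'$ is rational by Castelnuovo's criterion. The normal bundle of $E'$ is that of $J_+$, namely $L$, so $(S',E')$ is a Halphen pair. A rational surface with $K^2 = 0$ contains a $(-1)$-curve. Proposition~\ref{pduval} therefore gives a smooth curve $X \subset S'$ of genus $g$ which meets $E'$ transversally in one point.

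The corresponding $\iota$-stable curve in $P$ meets $J_+$ and $J_-$ transversally, in single points $p_+$ and $p_-$. It is irreducible. Indeed, otherwise it would have two components swapped by $\iota$, one of which meets $J_+$ but not $J_-$, whereas these sections are numerically equivalent. Let $\tilde{X}$ be its normalisation and $\psi$ the map induced by $\rho$. This map is non-constant since $\tilde{X}$ is not rational. Parts i) and iii) hold by construction, and ii) follows on restricting $\calo_P(J_+ - J_-) \simeq \rho^*L$ to $\tilde{X}$.

\section{Subfields of arbitrary genus} \label{sskl}

In this section, we fix data as in proposition~\ref{pcovers} and embed $k(X)$ in $\Skl(J,\tau)$. As before, the embedding comes from a bimodule of rank one.

\vspace{2mm}\noindent
\textbf{Proof of theorem~\ref{tskl}.} We extend $\sigma$ and $\iota$ to the field $k(J \times \tilde{X})$ by pulling back along $(z,\xi) \mapsto (z+\tau,\xi)$ and $(z,\xi) \mapsto (-z,\iota\xi)$. This is the function field of the curve $\tilde{X}_F$ over $F$, so $\sigma$ and $\iota$ act on the divisors of $\tilde{X}_F$. Let $\eta \in J(F)$ be the generic point and $\Gamma = \psi^*(\eta)$. This is an effective divisor on $\tilde{X}_F$ which does not contain $p_{\pm}$. We have $\iota\Gamma = \Gamma$ and $\sigma\Gamma = \psi^*(\eta + \tau)$. By proposition~\ref{pcovers}ii), there is a rational function $r$ on $\tilde{X}_F$ with
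$$ \divi r = \sigma\Gamma - \Gamma - p_+ + p_-. $$
The involution $\iota' = \sigma\iota$ changes the sign of this divisor, so $r\,\iota'(r)$ is an $\iota'$-invariant element of $F^*$. By Tsen's theorem, the norm from $F$ to $F^{\iota'}$ is surjective. After multiplying $r$ by an element of $F^*$, we may thus assume that $r\,\iota'(r) = 1$.

Consider the $F$-vector space
$$ B = H^0\bigl(\tilde{X}_F - \{p_+,p_-\}, \calo(\Gamma)\bigr). $$
The formula $t \cdot h = r\sigma(h)$ defines a $\sigma$-semilinear bijection of $B$, so $B$ is a left module over $F[t^{\pm 1};\sigma]$. The involution $\iota$ preserves $B$, and $r\,\iota'(r) = 1$ says precisely that $\iota t \iota = t^{-1}$ on $B$.

We check that $B$ is torsion-free of rank one. The operator $t$ raises the pole order at $p_+$ by one and lowers that at $p_-$ by one, whilst elements of $F^*$ change neither. Looking at the pole at $p_+$, we see that $B$ is torsion-free. Given $h_1,h_2 \in B$, there is an integer $l$ such that for every $n$, the $2n$ elements $t^ih_j$ with $0 \leq i < n$ lie in
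$$ H^0\bigl(\tilde{X}_F, \calo(\Gamma + (n+l)p_+ + lp_-)\bigr). $$
The dimension of this space is at most $n$ plus a constant. These elements are hence linearly dependent over $F$ for $n \gg 0$, so the rank is one.

It follows that $B$ embeds in a one dimensional left vector space $V$ over $F(t;\sigma)$, obtained by localisation. The involution $\iota$ extends semilinearly to $V$, and fixes the basis vector $1 \in B$. Let $p \in X$ be the image of $p_{\pm}$, and regard $R = \calo(X-p)$ as a subspace of $B$. For $f \in R$, there is a unique $\phi(f) \in F(t;\sigma)$ with $f = \phi(f) \cdot 1$. Multiplication by $f$ commutes with $F$ and $t$, and $R$ is commutative, so $\phi$ is an injective ring homomorphism. Since $f$ and 1 are both fixed by $\iota$, so is $\phi(f)$. Hence $\phi$ embeds $R$, and therefore $k(X)$, in $\Skl(J,\tau)$. This proves the theorem for $g \geq 1$, and any such field contains one of genus zero.
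\vspace{2mm}

The division algebras on Artin's list [A] which are not finite over their centres are the Sklyanin division algebras, together with the skew fields $k(Y)(t;\sigma)$ and $k(Y)(t;\delta)$. Here $Y$ is a smooth projective curve, $\sigma$ is an automorphism of infinite order and $\delta$ is a non-zero derivation.

\begin{cor} \label{cartin}
Let $k = \mathbb{C}$. Each of these division algebras contains function fields of curves of every genus.
\end{cor}
\textbf{Proof.} Mironov [Mi14] shows that for every $g \geq 1$, the Weyl algebra contains commuting non-scalar elements which satisfy the equation of a smooth curve of genus $g$. This deals with any division algebra containing the Weyl algebra. In particular it deals with $k(Y)(t;\delta)$, since $[\delta(f)^{-1}t,f] = 1$ whenever $f \in k(Y)$ has $\delta(f) \neq 0$.

If $Y$ has an automorphism $\sigma$ of infinite order, then $Y$ is rational or elliptic. In the first case, $k(Y)(t;\sigma)$ is either the Weyl skew field or $k_q(x,y)$ with $q$ not a root of unity, and the latter is covered by theorem~\ref{tmain}. In the second case, $\sigma$ is a translation and $k(Y)(t;\sigma)$ contains a Sklyanin division algebra. Theorem~\ref{tskl} completes the proof.

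\vspace{5mm}

\textbf{\large References}

\begin{itemize}
\item [{[A]}] M. Artin, ``Some problems on three-dimensional graded domains'', Representation theory and algebraic geometry, London Math. Soc. Lecture Note Series \textbf{238}, Cambridge Univ. Press (1997), p.1-19
\item [{[ABFS]}] E. Arbarello, A. Bruno, G. Farkas, G. Sacc\`a, ``Explicit Brill-Noether-Petri general curves'', Comment. Math. Helv. \textbf{91} (2016), p.477-91
\item [{[AC]}] V. Artamonov, P. M. Cohn, ``The skew field of rational functions on the quantum plane'', J. Math. Sci. \textbf{93} (1999), p.824-29
\item [{[AD]}] J. Alev, F. Dumas, ``Sur le corps des fractions de certaines alg\`ebres quantiques'', J. Algebra \textbf{170} (1994), p.229-65
\item [{[BC]}] J. Burchnall, T. Chaundy, ``Commutative ordinary differential operators'', Proc. London Math. Soc. \textbf{21} (1923), p.420-40
\item [{[BS]}] J. Bell, L. Small, ``Centralizers in domains of Gelfand-Kirillov dimension 2'', Bull. London Math. Soc. \textbf{36} (2004), p.779-85
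\item [{[CN]}] D. Chan, A. Nyman, ``Non-commutative Mori contractions and $\PP^1$-bundles'', Adv. Math. \textbf{245} (2013), p.327-81
\item [{[Dix]}] J. Dixmier, ``Sur les alg\`ebres de Weyl'', Bull. Soc. Math. France \textbf{96} (1968), p.209-42
\item [{[JSS]}] M. de Jeu, C. Svensson, S. Silvestrov, ``Algebraic curves for commuting elements in the $q$-deformed Heisenberg algebra'', J. Algebra \textbf{321} (2009), p.1239-55
\item [{[Kr]}] I. Krichever, ``Algebraic curves and non-linear difference equations'', Russian Math. Surveys \textbf{33} (1978), p.255-56
\item [{[KZ]}] I. Krichever, A. Zabrodin, ``Spin generalization of the Ruijsenaars-Schneider model, the non-abelian 2D Toda chain, and representations of the Sklyanin algebra'', Russian Math. Surveys \textbf{50} (1995), p.1101-50
\item [{[Mi07]}] A. Mironov, ``Discrete analogues of the Dixmier operators'', Sb. Math. \textbf{198} (2007), math-ph/0610064
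\item [{[Mi14]}] A. Mironov, ``Self-adjoint commuting ordinary differential operators'', Invent. Math. \textbf{197} (2014), p.417-31
\item [{[ML]}] L. Makar-Limanov, ``Centralizers in the quantum plane algebra'', Studies in Lie theory, Progr. Math. \textbf{243}, Birkh\"auser Boston (2006), p.411-16
\item [{[Mu]}] D. Mumford, ``An algebro-geometric construction of commuting operators and of solutions to the Toda lattice equation, Korteweg-de Vries equation and related non-linear equations'', Proc. Int. Symp. on Algebraic Geometry, Kyoto (1977), p.115-53
\item [{[R16]}] E. Rains, ``The noncommutative geometry of elliptic difference equations'', arXiv:1607.08876
\item [{[R19]}] E. Rains, ``The birational geometry of noncommutative surfaces'', arXiv:1907.11301
\item [{[Sa]}] H. Sakai, ``Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations'', Comm. Math. Phys. \textbf{220} (2001), p.165-229
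\item [{[Se]}] F. Serrano, ``Extension of morphisms defined on a divisor'', Math. Ann. \textbf{277} (1987), p.395-413
\item [{[TV]}] A. Treibich, J.-L. Verdier, ``Solitons elliptiques'', The Grothendieck Festschrift vol. 3, Progr. Math. \textbf{88}, Birkh\"auser Boston (1990), p.437-80
\item [{[VdB]}] M. Van den Bergh, ``A translation principle for the four-dimensional Sklyanin algebras'', J. Algebra \textbf{184} (1996), p.435-90
\end{itemize}

\end{document}
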